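\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remarks}[lemma]{Remarks}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Sp}{{\mathcal S}}
\newcommand{\SO}{{\rm SO}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{A Nearly Hilbertian Space\\ without a Finite-Dimensional Decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using random rotations, we construct a separable uniformly convex Banach space which has the uniform approximation property but fails the $\pi$-property, and hence has no finite-dimensional decomposition. The Euclidean distortion of its $k$-dimensional subspaces may grow arbitrarily slowly with $k$. This answers a question of Johnson and Szankowski.
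\end{abstract}

\section{Introduction and Results} \label{sec:intro}

The approximation properties of a Banach space describe how well its identity operator can be reached from operators of finite rank (see~\cite{Ca} for a survey). A space has the {\it bounded approximation property} if the identity is the pointwise limit of a bounded net of finite-rank operators, and the {\it $\pi$-property} if these operators can be taken to be projections. A space with a basis, or more generally with a finite-dimensional Schauder decomposition (FDD), has the $\pi$-property. Enflo~\cite{En} found the first space without the approximation property. Later Szarek~\cite{Sz2} constructed a superreflexive space with an FDD and without a basis, and Read~\cite{Re}, in an unpublished manuscript, constructed a space with the bounded approximation property and without the $\pi$-property.

This note concerns spaces in which approximation is available for local reasons. Following Pe{\l}czy\'nski and Rosenthal~\cite{PR}, a space has the {\it $\lambda$-uniform approximation property} ($\lambda$-UAP) if every $k$-dimensional subspace is fixed pointwise by an operator of norm at most $\lambda$ whose rank is bounded in terms of $k$ alone. It has the {\it uniform projection property} if, for some $\lambda$, this operator can always be chosen to be a projection. The $L_p$ spaces have both properties~\cite{PR}, and reflexive Orlicz spaces have the UAP~\cite{LT}. To our knowledge it has been open whether the UAP implies the uniform projection property, or even the $\pi$-property.

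A second local reason for approximation is proximity to Hilbert space. For a Banach space $X$ put
$$ d_k(X) = \sup \bigl\{ d(G,\ell_2^{\dim G}) \, : \, G \subseteq X, \ \dim G \leq k \bigr\}, $$
where $d$ is the Banach--Mazur distance. The following theorem is due to Johnson and Szankowski~\cite{JS}.

\begin{theorem} \label{thm-JS}
There is a sequence $(\delta^0_k)$ in $(1,\infty)$, tending to infinity, such that every Banach space $X$ with $d_k(X) \leq \delta_k^0$ for all $k$ has the approximation property.
\end{theorem}

They asked whether a separable space for which $d_k(X)$ grows slowly enough must have an FDD. For weak Hilbert spaces, which are close to Hilbert space in a different sense, this is true by a theorem of Maurey and Pisier (see~\cite{Mas}). Our first result gives a negative answer to this question and to both questions about the UAP. All spaces in this note are real.

\begin{theorem} \label{thm-main}
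Let $(\delta_k)$ be any sequence in $(1,\infty)$ which tends to infinity. There is a separable uniformly convex Banach space $X$ such that:
\begin{enumerate}
\item[{\rm (i)}] $d_k(X) \leq \delta_k$ for every $k$;
\item[{\rm (ii)}] $X$ has the $\lambda$-UAP for every $\lambda>1$;
\item[{\rm (iii)}] neither $X$ nor $X \oplus \ell_2$ has the $\pi$-property.
\end{enumerate}
In particular, $X$ has no FDD and fails the uniform projection property.
\end{theorem}

Together with Theorem~\ref{thm-JS}, this gives a hereditary version.

\begin{corollary} \label{cor-hereditary}
There is a separable uniformly convex space without the $\pi$-property, all of whose closed subspaces have the $\lambda$-UAP for every $\lambda>1$.
\end{corollary}

The space $X$ is an $\ell_2$-sum of renormings of Hilbert space. We fix some notation in order to describe them. The Euclidean norms of $\R^n$ and $\ell_2$ are denoted by $|\cdot|$, the Hilbert--Schmidt norm by $\|\cdot\|_2$, and the adjoint of an operator $A$ by $A^T$. We write $(e_m)_{m \geq 1}$ for the standard basis of $\ell_2$, and $V$ for the unilateral shift, $Ve_m=e_{m+1}$. The relation $f \lesssim g$ means that $f \leq Kg$ for a universal constant $K$.

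An element $x=(x_1,\ldots,x_n)$ of $(\ell_2)^n$ is regarded as a matrix with $n$ infinite rows. Thus a real matrix with $n$ columns acts on $x$ from the left, and for $\zeta \in \ell_2$ one has $x\zeta=(\langle x_i,\zeta\rangle)_{i \leq n} \in \R^n$. We set $Vx=(Vx_1,\ldots,Vx_n)$, and $v \otimes \xi=(v_1\xi,\ldots,v_n\xi)$ for $v \in \R^n$ and $\xi \in \ell_2$. The space $\ell_q^N(\ell_2)$ is $(\ell_2)^N$ with the norm $\|y\|=(\sum_j |y_j|^q)^{1/q}$.

\begin{definition} \label{def-H}
Let $n \geq 4$ be even, let $2<q\leq 4$, and put
$$ N=3n, \qquad D=N^{1/2-1/q}. $$
Split a rotation $O \in \SO(N)$ into three $N \times n$ blocks, $O=(A_0 \ A_1 \ A_2)$. The space $H=H(n,q,O)$ is $(\ell_2)^n$ with the norm
$$ \|x\|_H = \|\A x\|_{\ell_q^N(\ell_2)}, \quad \text{where} \quad \A x = A_0x+A_1Vx. $$
\end{definition}

Since $\|\A x\|_2=\sqrt2\,\|x\|_2$, the space $H$ is $D$-isomorphic to $\ell_2$. Denote by $\pi(Y) \in [1,\infty]$ the infimum of all $\lambda$ for which the identity of $Y$ is the pointwise limit of a net of finite-rank projections of norm at most $\lambda$. For a suitable rotation $\pi(H)$ is large, and it remains large after adding any space whose $n$-dimensional subspaces are not too far from Euclidean.

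\begin{theorem} \label{thm-block}
For all $n$ and $q$ as in Definition~\ref{def-H} there is $O \in \SO(N)$ such that, for every Banach space $F$,
$$ \pi(H \oplus_2 F) \gtrsim \Bigl( D^{-1/10}+\frac{d_n(F)}{D} \Bigr)^{-1/4}. $$
\end{theorem}

The main ingredient in the proof is a description of the operators on $H$. To a bounded operator $T$ on $H$ we attach its {\it partial trace}, the operator $\tau(T)$ on $\ell_2$ given by
$$ \langle \tau(T)\xi,\zeta \rangle = \frac1n \Tr \bigl( v \mapsto T(v \otimes \xi)\zeta \bigr), \qquad \xi,\zeta \in \ell_2, $$
where the trace is that of an operator on $\R^n$. The map $\tau$ is linear and $\tau(I)=I$. Moreover, $\tau(T)$ is the average of the $n$ diagonal blocks of $T$, so it has finite rank whenever $T$ does.

\begin{theorem} \label{thm-trace}
For all $n$ and $q$ as in Definition~\ref{def-H} there is $O \in \SO(N)$ with the following properties.
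\begin{enumerate}
\item[{\rm (i)}] If $T,T' \colon H \to H$ have norm at most one, then $\|\tau(T)\| \leq 9$ and
$$ \|\tau(TT')-\tau(T)\tau(T')\| \lesssim D^{-1/10}, \qquad \|\tau(T)V-V\tau(T)\| \lesssim D^{-1/10}. $$
\item[{\rm (ii)}] If $F$ is a Banach space, and $T \colon H \to F$ and $S \colon F \to H$ have norm at most one, then $\|\tau(ST)\| \leq 9d_n(F)/D$.
\end{enumerate}
\end{theorem}

\noindent{\bf A Quick Proof Overview:}
The probabilistic step has a parallel in the work of Gluskin and Ostrover~\cite{GO} on the symplectic capacity of a randomly rotated convex body. They test a random conjugate $O^TJO$ of the complex structure by traces. These traces form a subgaussian process, and so their supremum is controlled by the size of the set of tests. We treat in the same way the random conjugates $A_0A_0^T$, $A_2A_2^T$ and $A_1A_0^T$ of three fixed matrices, with two sets of tests (Lemma~\ref{lem-random}). The first consists of the matrix units, as for the rotated cube. The second consists of pairs of sparse matrices. Both sets are so small that a single net can replace the majorizing measure theorem used in~\cite{GO}.

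By the Hahn--Banach theorem, an operator on $H$ gives rise to $N \times N$ matrices with entries in $\ell_2$, whose rows are nearly sparse, and which satisfy a linear relation involving $O$. The estimates for the two processes force such a matrix to be nearly scalar (Proposition~\ref{prop-scalar}), and this gives Theorem~\ref{thm-trace}. A finite-rank projection therefore has a partial trace which is nearly idempotent and nearly commutes with $V$. Since $V$ is an isometry which is not onto, such an operator cannot be close to the identity on $e_1$ (Lemma~\ref{lem-shift}). Finally, the estimates depend on $n$ and $q$ only through $D$. We can thus keep $D$ large while bringing $q$ as close to $2$ as we wish. The background material is collected in Section~\ref{sec:prelim}, and the proofs are given in Section~\ref{sec:proofs}.

\begin{remarks} {\rm
(i) Random finite-dimensional spaces on which every operator is nearly scalar go back to Gluskin~\cite{Gl} and Szarek~\cite{Sz1}. Summing random blocks with exponents that tend to $2$ is the scheme of Szarek~\cite{Sz2}, and Mankiewicz~\cite{Ma} used the near multiplicativity of the resulting scalars. In those constructions the blocks are finite-dimensional, and therefore form an FDD. Here the blocks are infinite-dimensional, and the scalar is replaced by the operator $\tau(T)$.

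(ii) Lemma~\ref{lem-shift} is a quantitative form of Halmos's observation~\cite{Ha} that the shift is not quasitriangular. Shifts and index obstructions were used for other purposes in Banach space theory by Gowers and Maurey~\cite{GoM}. We know Read's example only through its mention in the literature, and use nothing from it.

(iii) The space $X$ contains a complemented copy of $\ell_2$, so it has uniformly bounded projections of every finite rank. The obstruction concerns only projections which approximate the identity. In this respect our problem differs from those about all projections of a prescribed rank, for which see~\cite{Ko,ST}.
}
\end{remarks}

\section{Preliminaries} \label{sec:prelim}

Throughout, $n,q,N,D$ and $A_0,A_1,A_2$ are as in Definition~\ref{def-H}, and $\mu$ is the Haar probability measure on $\SO(N)$.

\subsection{Concentration of measure and subgaussian maxima}

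We use the following inequality from~\cite{GM}.

\begin{theorem}[{\bf Gromov--Milman}] \label{thm-GM}
There are universal constants $K,c>0$ such that every function $f \colon \SO(N) \to \R$ which is $L$-Lipschitz for the Hilbert--Schmidt distance satisfies
$$ \mu \{ |f-\E_\mu f| \geq t \} \leq K \exp(-cNt^2/L^2), \qquad t>0. $$
\end{theorem}

A union bound and an integration in $t$ show that any $M \geq 2$ such functions $f_1,\ldots,f_M$ satisfy
\begin{equation} \label{eq-max}
\E_\mu \max_{a \leq M} |f_a-\E_\mu f_a| \lesssim L \sqrt{\frac{\log M}{N}}.
\end{equation}

\subsection{An average over the special orthogonal group}

Put
$$ \Pi_0=A_0A_0^T, \qquad \Pi_2=A_2A_2^T, \qquad \Gamma=A_1A_0^T. $$
Each of these matrices has the form $OUO^T$ for a fixed contraction $U$. It is therefore a contraction, and a $2$-Lipschitz function of $O$ for the Hilbert--Schmidt norm. Moreover, $\Pi_0$ and $\Pi_2$ are orthogonal projections of rank $n$ with $\Pi_0\Pi_2=0$. For real $N \times N$ matrices $C,C'$ define the random variable
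$$ Z_{C,C'}(O) = \Tr \bigl( C^T\Pi_2 (C\Pi_0+C'\Gamma) \bigr), $$
and let $C^\circ=C-N^{-1}\Tr(C)I$ be the traceless part of $C$.

\begin{lemma} \label{lem-mean}
One has $\E_\mu \Pi_0=I/3$, $\E_\mu \Gamma=0$, and $\E_\mu Z_{C,C'} \geq \frac1{10}\|C^\circ\|_2^2$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-mean}}]
The first identity follows from rotation invariance. Since $n$ is even, the substitution $A_1 \mapsto -A_1$ preserves $\mu$. Hence both $\Gamma$ and $\Tr(C^T\Pi_2C'\Gamma)$ have mean zero.

Consider the linear map $\Psi(C)=\E_\mu \Pi_2C\Pi_0$. Changing the sign of one column of $A_1$ does not affect $\Pi_0$ or $\Pi_2$, so the average may equally be taken over ${\rm O}(N)$. Thus $\Psi$ commutes with orthogonal conjugations, and by the classical invariant theory of ${\rm O}(N)$,
$$ \Psi(C)=aC+bC^T+c\Tr(C)I $$
for some $a,b,c \in \R$. Now $\Psi(I)=0$, the trace of the map $\Psi$ is $\Tr\Pi_2 \cdot \Tr\Pi_0=n^2$, and the trace of the map $C \mapsto \Psi(C^T)$ is $\E_\mu\Tr(\Pi_2\Pi_0)=0$. These three facts read
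$$ a+b+Nc=0, \qquad N^2a+Nb+Nc=n^2, \qquad Na+N^2b+Nc=0. $$
It follows that $b=c=-a/(N+1)$ and $a \geq 1/9$. Since $\Pi_0\Pi_2=0$, the quantity $\Tr(C^T\Pi_2C\Pi_0)$ does not change when $C$ is replaced by $C^\circ$. Its mean is therefore at least $(a-|b|)\|C^\circ\|_2^2$, and $a-|b| \geq 1/10$ because $N \geq 12$.
\end{proof}

\subsection{Finite-rank operators which nearly commute with the shift}

\begin{lemma} \label{lem-shift}
Let $u$ be a finite-rank operator on $\ell_2$, and let $M \geq 1$ and $\theta>0$ satisfy
$$ \|u\| \leq M, \qquad \|u^2-u\| \leq \theta, \qquad \|uV-Vu\| \leq \theta. $$
Then $|\langle ue_1,e_1\rangle| \leq 58M^2\theta$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-shift}}]
We may assume that $26M\theta \leq 1$, since otherwise the bound $\|u\|\leq M$ suffices. Define $w=(I-4(u-u^2))^{-1/2}$ by the binomial series. Then $w-I$ has finite rank and $\|w-I\| \leq 4\theta$. The operator $r=\frac12I+(u-\frac12I)w$ satisfies $(2r-I)^2=I$, so it is a projection. From $r-u=(u-\frac12I)(w-I)$ we see that $r$ has finite rank, and that
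$$ \|r-u\| \leq 6M\theta, \qquad \|rV-Vr\| \leq 13M\theta \leq \tfrac12. $$

For $y$ in the range of $r$ we thus have $|rVy-Vy| \leq 13M\theta|y|$, and in particular $|rVy| \geq |y|/2$. This range is finite-dimensional, so $rV$ maps it onto itself. Hence $re_1=rVy$ for some $y$ in the range with $|y| \leq 2|re_1| \leq 4M$. Since $Vy$ is orthogonal to $e_1$,
$$ |\langle re_1,e_1\rangle| = |\langle rVy-Vy,e_1\rangle| \leq 52M^2\theta. $$
Adding $\|r-u\|$ completes the proof.
\end{proof}

\subsection{Ultraproducts and uniform approximation}

The next lemma is a standard argument (cf.~\cite{He,LT}), which rests on two known facts. First, by a theorem of Grothendieck, the identity of a reflexive space with the approximation property is a pointwise limit of finite-rank operators of norm at most one (see~\cite[Chapter~5]{Ry}). Second, the dual of a reflexive ultraproduct is the ultraproduct of the duals (see~\cite{He}). All ultraproducts below are taken along free ultrafilters on ${\mathbb N}$.

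\begin{lemma} \label{lem-ultra}
Let $(Y_m)$ be a sequence of Banach spaces such that every ultraproduct of a subsequence is reflexive and has the approximation property. Then for every $k$ and every $\lambda>1$ there is $l$ with the following property. For $m \geq l$, every subspace of $Y_m$ of dimension at most $k$ is fixed pointwise by an operator on $Y_m$ of norm at most $\lambda$ and rank at most $l$.
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-ultra}}]
It is enough to treat subspaces of dimension exactly $k$. If the assertion fails, then after passing to a subsequence we find $k$-dimensional subspaces $G_m \subseteq Y_m$ which admit no such operator of rank at most $m$. Let $(y_{m,a})_{a \leq k}$ be an Auerbach basis of $G_m$, with biorthogonal functionals $f_{m,a} \in Y_m^*$ of norm one.

On an ultraproduct of the $Y_m$ there is a finite-rank operator $T$, with $\|T\| \leq 1$, which moves each of the $k$ vectors $(y_{m,a})_m$ by less than $(\lambda-1)/2k$. By the description of the dual, $T$ is the ultraproduct of operators $T_m$ whose ranks are at most that of $T$, and $\|T_m\|$ tends to $\|T\|$ along the ultrafilter. The operators
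$$ y \mapsto T_my+\sum_{a \leq k} f_{m,a}(y)\,(y_{m,a}-T_my_{m,a}) $$
fix $G_m$ pointwise, have bounded rank, and have norm at most $\lambda$ for infinitely many $m$. This is a contradiction.
\end{proof}

\section{Proof of the Main Results} \label{sec:proofs}

We begin with the choice of the rotation. Let $p$ be the exponent conjugate to $q$, so that $D=N^{1/p-1/2}$, and put
$$ \varepsilon=D^{-1/10}, \qquad s=\lceil N^{1/5} \rceil. $$
Let $\Sp$ be the set of real $N \times N$ matrices in which every row has at most $s$ non-zero entries and Euclidean norm at most one, and every column has Euclidean norm at most $s$.

\begin{lemma} \label{lem-random}
There is $O \in \SO(N)$ for which
\begin{align}
\max_{i \neq j} \bigl( |(\Pi_0)_{ij}|+|\Gamma_{ij}| \bigr) & \lesssim \sqrt{\frac{\log N}{N}}, \label{eq-entries} \\
\sup_{C,C' \in \Sp} |Z_{C,C'}(O)-\E_\mu Z_{C,C'}| & \lesssim N^{9/10}\sqrt{\log N}. \label{eq-process}
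\end{align}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-random}}]
By Markov's inequality it suffices to bound the expectations of the two left-hand sides. The off-diagonal entries of $\Pi_0$ and $\Gamma$ are centered $2$-Lipschitz functions, so the first bound follows from~\eqref{eq-max}.

For the second, let $C \in \Sp$. Then $\|C\|_2 \leq \sqrt N$, and the Cauchy--Schwarz inequality in each row gives
$$ |Cv|^2 \leq s \sum_{i,j} C_{ij}^2v_j^2 \leq s^3|v|^2, \qquad v \in \R^N. $$
Thus a product of two elements of $\Sp$ (or their transposes) and of contractions has Hilbert--Schmidt norm at most $s^{3/2}\sqrt N$. Varying the random factors one at a time, we find that $Z_{C,C'}$ is $8s^{3/2}\sqrt N$-Lipschitz on $\SO(N)$ for all $C,C' \in \Sp$.

There are at most $N^{sN}$ ways of choosing $s$ positions in each row. By the volumetric estimate, $\Sp$ therefore has a $(1/N)$-net, in the Hilbert--Schmidt norm, of cardinality at most $N^{sN}(1+2N^{3/2})^{sN}$. Replacing $C$ and $C'$ by the nearest points of the net changes $Z_{C,C'}$ by at most $4/\sqrt N$, uniformly in $O$. Applying~\eqref{eq-max} to the pairs of points of the net, we obtain
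$$ \E_\mu \sup_{C,C' \in \Sp} |Z_{C,C'}-\E_\mu Z_{C,C'}| \lesssim s^{3/2}\sqrt{sN\log N} \lesssim N^{9/10}\sqrt{\log N}, $$
as required.
\end{proof}

From now on $O$ is the rotation given by Lemma~\ref{lem-random}. We shall work with $N \times N$ matrices $B=(B_{ij})$ whose entries lie in $\ell_2$. For such a matrix and $\xi \in \ell_2$, let $B(\xi)$ be the real matrix $(\langle B_{ij},\xi\rangle)$, and abbreviate $B_m=B(e_m)$. For $\eta \in \ell_2$, let $\eta I$ be the diagonal matrix with all diagonal entries equal to $\eta$. We use the two norms
$$ \|B\|_2=\Bigl( \sum_{i,j}|B_{ij}|^2 \Bigr)^{1/2}, \qquad \nu(B)=\Bigl( \sum_j \Bigl( \sum_i |B_{ij}|^2 \Bigr)^{p/2} \Bigr)^{1/p}. $$
By H\"older's inequality, if $B$ has at most $k$ non-zero columns, then
\begin{equation} \label{eq-holder}
\nu(B) \leq k^{1/p-1/2}\|B\|_2.
\end{equation}

\begin{proposition} \label{prop-scalar}
Let $B$ be an $N \times N$ matrix with entries in $\ell_2$, such that $\sum_j |B_{ij}|^p \leq 1$ for every $i$, and
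\begin{equation} \label{eq-relation}
\Pi_2 \bigl( B(\xi)\Pi_0+B(V\xi)\Gamma \bigr)=0 \quad \text{for every } \xi \in \ell_2.
\end{equation}
Then there is $\eta \in \ell_2$ such that $\nu(B-\eta I) \lesssim \varepsilon N^{1/p}$.
\end{proposition}

\begin{proof}[{\bf Proof of Proposition~\ref{prop-scalar}}]
We first split $B$ into three parts. Let $R$ be obtained from $B$ by replacing, in each row, the $s$ entries of largest norm by zero. The entries of $R$ have norm at most $s^{-1/p}$. Hence $\sum_j|R_{ij}|^2 \leq s^{1-2/p} \leq D^{-2/5}$ for every $i$, and
\begin{equation} \label{eq-R}
\|R\|_2 \leq \varepsilon^2\sqrt N.
\end{equation}
Let $\Lambda$ be the set of those $j$ for which $\sum_i |(B-R)_{ij}|^2>s^2$. Write $B-R=C+W$, where $W$ consists of the columns indexed by $\Lambda$, and $C$ of the remaining ones. Since $\|B\|_2 \leq \sqrt N$, we have $|\Lambda| \leq N/s^2$, and~\eqref{eq-holder} gives
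\begin{equation} \label{eq-W}
\nu(W) \leq s^{1-2/p}N^{1/p} \leq \varepsilon^4N^{1/p}.
\end{equation}
The real matrix $(|C_{ij}|)$ belongs to $\Sp$. We will show that $C$ is close to $\eta I$, where $\eta=N^{-1}\sum_i C_{ii}$.

For a matrix $U$ with entries in $\ell_2$, put
$$ \beta(U)=\sum_{m \geq 1} \Tr \bigl( C_m^T\Pi_2(U_m\Pi_0+U_{m+1}\Gamma) \bigr). $$
This is a linear functional, and $|\beta(U)| \leq 2\sqrt N\,\|U\|_2$. By~\eqref{eq-relation} we have $\beta(B)=0$, so that by~\eqref{eq-R},
\begin{equation} \label{eq-beta}
\beta(C) \leq 2\varepsilon^2N+|\beta(W)|.
\end{equation}

To estimate $\beta(W)$, let $Q$ be the coordinate projection of $\R^N$ onto $\R^\Lambda$. Since $W=WQ$, the Cauchy--Schwarz inequality gives
$$ |\beta(W)| \leq \bigl( \|C\Pi_0Q\|_2+\|C\Gamma^TQ\|_2 \bigr) \|W\|_2. $$
Let $j \in \Lambda$. The $j$-th column of $C$ vanishes, so the sum $\sum_l C_{il}(\Pi_0)_{lj}$ involves only off-diagonal entries of $\Pi_0$. Since $\sum_l|C_{il}| \leq \sqrt s$, it follows from~\eqref{eq-entries} that $|(C\Pi_0)_{ij}|^2 \lesssim s(\log N)/N$. The same holds for $(C\Gamma^T)_{ij}$. Each of the two matrices has at most $N^2/s^2$ such entries, and therefore
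\begin{equation} \label{eq-betaW}
|\beta(W)| \lesssim N\sqrt{\frac{\log N}{s}} \leq N^{9/10}\sqrt{\log N}.
\end{equation}

Next we bound $\beta(C)$ from below. Let $(g_m)$ be independent standard gaussian variables, and consider the real random matrices
$$ G=\sum_{m \geq 1} g_mC_m, \qquad G'=\sum_{m \geq 1} g_mC_{m+1}. $$
Then $\beta(C)=\E_g Z_{G,G'}(O)$ and $\E_g\|G^\circ\|_2^2=\|C-\eta I\|_2^2$. The entries $G_{ij}$ and $G'_{ij}$ are centered gaussians of variance at most $|C_{ij}|^2$. Let $t$ be the least number in $[1,\infty)$ such that $|G_{ij}|,|G'_{ij}| \leq t|C_{ij}|$ for all $i,j$. Then $\E_g t^2 \lesssim \log N$, and both $G/t$ and $G'/t$ lie in $\Sp$. We apply Lemma~\ref{lem-mean} and~\eqref{eq-process} to this pair, multiply by $t^2$, and take the expectation. This yields
\begin{equation} \label{eq-betaC}
\tfrac1{10}\|C-\eta I\|_2^2-\beta(C) \lesssim N^{9/10}(\log N)^{3/2}.
\end{equation}

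Since $q \leq 4$, we have $\varepsilon^2 \geq N^{-1/20}$, and hence $N^{9/10}(\log N)^{3/2} \lesssim \varepsilon^2N$. Inequalities~\eqref{eq-beta}, \eqref{eq-betaW} and~\eqref{eq-betaC} now show that $\|C-\eta I\|_2 \lesssim \varepsilon\sqrt N$. Finally, by~\eqref{eq-holder}, \eqref{eq-R} and~\eqref{eq-W},
$$ \nu(B-\eta I) \leq N^{1/p-1/2}\bigl( \|C-\eta I\|_2+\|R\|_2 \bigr)+\nu(W) \lesssim \varepsilon N^{1/p}, $$
which proves the proposition.
\end{proof}

The next lemma explains the choice of the norm $\nu$. For a matrix $B$ with entries in $\ell_2$ and $y \in (\ell_2)^N$, write
$$ B \cdot y=\Bigl( \sum_j \langle B_{ij},y_j \rangle \Bigr)_{i \leq N} \in \R^N. $$
In particular, $(\eta I)\cdot y=y\eta$.

\begin{lemma} \label{lem-pairing}
Let $\xi \in \ell_2$ be a unit vector, and $g$ a standard gaussian vector in $\R^n$. Then
\begin{equation} \label{eq-gauss}
\bigl( \E \|g \otimes \xi\|_H^q \bigr)^{1/q} \leq 3N^{1/q}.
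\end{equation}
Moreover, if $T' \colon H \to H$ has norm at most one, $B$ is an $N \times N$ matrix with entries in $\ell_2$, and $a \in \{0,1\}$, then
\begin{equation} \label{eq-pairing}
\bigl| \Tr \bigl( v \mapsto A_a^T (B \cdot \A T'(v \otimes \xi)) \bigr) \bigr| \leq 3N^{1/q}\,\nu(B).
\end{equation}
\end{lemma}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-pairing}}]
The $j$-th row of $\A(g \otimes \xi)$ is $(A_0g)_j\,\xi+(A_1g)_j\,V\xi$. Both coefficients are centered gaussians of variance at most one, so their $L_q$ norms are at most $3^{1/4}<3/2$. This gives~\eqref{eq-gauss}.

Define $M_j \colon \R^n \to \ell_2$ by $M_jv=(\A T'(v \otimes \xi))_j$. Since $q \geq 2$,
$$ \sum_j \|M_j\|_2^q=\sum_j \bigl(\E|M_jg|^2\bigr)^{q/2} \leq \E\|T'(g \otimes \xi)\|_H^q \leq 3^qN. $$
The $j$-th column of $B$ defines an operator $L_j \colon \ell_2 \to \R^N$, with $\|L_j\|_2^2=\sum_i|B_{ij}|^2$. The trace in~\eqref{eq-pairing} equals $\sum_j \Tr(A_a^TL_jM_j)$. Its modulus is at most $\sum_j\|L_j\|_2\|M_j\|_2$, and H\"older's inequality completes the proof.
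\end{proof}

We now turn to the results stated in Section~\ref{sec:intro}.

\begin{proof}[{\bf Proof of Theorem~\ref{thm-trace}}]
The matrices $A_0,A_1,A_2$ are isometries with mutually orthogonal ranges. Hence, for $x \in H$ and $\zeta \in \ell_2$,
\begin{equation} \label{eq-recover}
A_0^T(\A x)\zeta=x\zeta, \qquad A_1^T(\A x)\zeta=x(V^T\zeta), \qquad \Pi_2(\A x)\zeta=0.
\end{equation}
Let $\xi,\zeta \in \ell_2$ be unit vectors. Inequality~\eqref{eq-pairing}, with $a=0$ and $B=\zeta I$, shows that $|\langle \tau(T')\xi,\zeta\rangle| \leq 3N/n=9$. Thus the partial trace of an operator of norm at most one has norm at most $9$.

For each $i$, the functional $\A x \mapsto \langle (\A Tx)_i,\zeta\rangle$ has norm at most one on the subspace $\A(H)$ of $\ell_q^N(\ell_2)$. Extending these $N$ functionals by the Hahn--Banach theorem, we obtain a matrix $B$, with $\sum_j|B_{ij}|^p \leq 1$ for every $i$, such that
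$$ (\A Tx)\zeta=B \cdot \A x, \qquad x \in H. $$
For $x=v \otimes \xi$ the right-hand side equals $B(\xi)A_0v+B(V\xi)A_1v$, while the left-hand side is annihilated by $\Pi_2$. Thus $\Pi_2(B(\xi)A_0+B(V\xi)A_1)=0$, and multiplying by $A_0^T$ on the right gives~\eqref{eq-relation}. Let $\eta$ be the vector provided by Proposition~\ref{prop-scalar}. It depends on $T$ and $\zeta$, but not on $T'$ or $\xi$.

In the identity
$$ (\A Tx)\zeta-(\A x)\eta=(B-\eta I)\cdot \A x $$
we put $x=T'(v \otimes \xi)$, apply $A_0^T$ or $A_1^T$, and take the trace in $v$. Using~\eqref{eq-recover} and~\eqref{eq-pairing}, and dividing by $n$, we obtain
\begin{align}
\bigl| \langle \tau(TT')\xi,\zeta\rangle-\langle \tau(T')\xi,\eta\rangle \bigr| & \lesssim \varepsilon, \label{eq-first} \\
\bigl| \langle \tau(TT')\xi,V^T\zeta\rangle-\langle \tau(T')\xi,V^T\eta\rangle \bigr| & \lesssim \varepsilon. \notag
\end{align}
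For $T'=I$, these inequalities say that
\begin{equation} \label{eq-eta}
|\tau(T)^T\zeta-\eta| \lesssim \varepsilon, \qquad |\tau(T)^TV^T\zeta-V^T\eta| \lesssim \varepsilon.
\end{equation}
Eliminating $\eta$ from~\eqref{eq-eta} gives $\|\tau(T)V-V\tau(T)\| \lesssim \varepsilon$. Since $\|\tau(T')\| \leq 9$, we may also replace $\eta$ by $\tau(T)^T\zeta$ in~\eqref{eq-first}, which gives $\|\tau(TT')-\tau(T)\tau(T')\| \lesssim \varepsilon$. This proves part (i).

For part (ii), let $F_0=\{T(v \otimes \xi) : v \in \R^n\} \subseteq F$. Equip $F_0$ with a Euclidean norm $|\cdot|_0$ such that $\|y\|_F \leq |y|_0 \leq d_n(F)\|y\|_F$. Define $T_0 \colon \R^n \to F_0$ and $S_0 \colon F_0 \to \R^N$ by
$$ T_0v=T(v \otimes \xi), \qquad S_0y=(\A Sy)\zeta. $$
By~\eqref{eq-gauss}, $\|T_0\|_2=(\E|T_0g|_0^2)^{1/2} \leq 3d_n(F)N^{1/q}$. Each coordinate of $S_0$ is a functional of norm at most one on $(F_0,|\cdot|_0)$, so $\|S_0\|_2 \leq \sqrt N$. Therefore
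$$ |\langle \tau(ST)\xi,\zeta\rangle|=\frac1n \bigl|\Tr(A_0^TS_0T_0)\bigr| \leq \frac{3d_n(F)N^{1/q+1/2}}{n}=\frac{9d_n(F)}{D}, $$
and the theorem is proved.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-block}}]
Suppose that a net of finite-rank projections of norm at most $\lambda$ converges pointwise to the identity of $H \oplus_2 F$. Necessarily $\lambda \geq 1$. Write a member of the net in block form,
$$ P=\begin{pmatrix} P_{11} & P_{12} \\ P_{21} & P_{22} \end{pmatrix}, $$
and put $u=\tau(P_{11})$. The number $\langle ue_1,e_1\rangle$ depends only on the restriction of $P$ to the $n$-dimensional subspace $\R^n \otimes e_1$, and it tends to $1$ along the net. We may thus choose $P$ so that $\langle ue_1,e_1\rangle \geq 1/2$.

The operator $u$ has finite rank. Since $P_{11}-P_{11}^2=P_{12}P_{21}$, we have
$$ u^2-u=\bigl( \tau(P_{11})^2-\tau(P_{11}^2) \bigr)-\tau(P_{12}P_{21}). $$
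Theorem~\ref{thm-trace} therefore gives
$$ \|u\| \leq 9\lambda, \qquad \|u^2-u\| \lesssim \lambda^2\Bigl( \varepsilon+\frac{d_n(F)}{D} \Bigr), \qquad \|uV-Vu\| \lesssim \lambda\varepsilon. $$
By Lemma~\ref{lem-shift}, $\lambda^4(\varepsilon+d_n(F)/D) \gtrsim 1$, which is the desired bound.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-main}}]
Put $\delta=\min\{2,\inf_k\delta_k\}$, and note that $\delta>1$. We first record Clarkson's inequality: for $y,z \in \ell_q^N(\ell_2)$,
\begin{equation} \label{eq-clarkson}
\|y+z\|^2+\|y-z\|^2 \leq 2^{2-2/q}\bigl( \|y\|^2+\|z\|^2 \bigr).
\end{equation}
To verify it, sum the inequalities $|y_j+z_j|^q+|y_j-z_j|^q \leq (2|y_j|^2+2|z_j|^2)^{q/2}$ over $j$, and then use the triangle inequality in $\ell_{q/2}$ on the right and H\"older's inequality on the left. Inequality~\eqref{eq-clarkson} passes to subspaces and to $\ell_2$-sums, and becomes weaker as $q$ increases. For $q=2$ it is equivalent to the parallelogram law. By the compactness of the Banach--Mazur compacta, for each $k$ there is $q(k) \in (2,4]$ such that every space $Y$ which satisfies~\eqref{eq-clarkson} with $q=q(k)$ has $d_k(Y) \leq \delta$.

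Let $D_j=2^{2^j}$ for $j \geq 0$, and set $n_0=k_0=1$ and $q_0=4$. For $j \geq 1$ we choose $k_j$, $n_j$ and $q_j$ inductively. First take $k_j>\max\{k_{j-1},n_{j-1}\}$ such that $\delta_k \geq D_j$ for all $k>k_j$. Then take an even $n_j \geq 4$ so large that the exponent $q_j$ defined by
$$ (3n_j)^{1/2-1/q_j}=D_j $$
satisfies $2<q_j \leq \min\{q_{j-1},\,q(k_j),\,2+1/j\}$. Let $H_j=H(n_j,q_j,O_j)$, where $O_j$ is given by Theorem~\ref{thm-block}, and define
$$ X=\Bigl( \bigoplus_{j \geq 1} H_j \Bigr)_{\ell_2}, \qquad X_{\leq j}=\Bigl( \bigoplus_{i \leq j} H_i \Bigr)_{\ell_2}, \qquad X_{>j}=\Bigl( \bigoplus_{i>j} H_i \Bigr)_{\ell_2}. $$
The space $X$ is separable. Each $H_j$ embeds isometrically in $L_{q_j}$ with $2<q_j \leq 4$. The summands thus have a common modulus of convexity, and $X$ is uniformly convex by Day's theorem~\cite{Da}.

By construction, $X_{\leq j}$ is $D_j$-isomorphic to a Hilbert space, and $d_k(X_{>j}) \leq \delta$ for $k \leq k_{j+1}$. A subspace of $Y \oplus_2 Y'$ is contained in the sum of its two projections, so that
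\begin{equation} \label{eq-sum}
d_k(Y \oplus_2 Y') \leq \max\{d_k(Y),d_k(Y')\}.
\end{equation}
Hence $d_k(X) \leq \delta \leq \delta_k$ for $k \leq k_1$, and $d_k(X) \leq D_j \leq \delta_k$ for $k_j<k \leq k_{j+1}$ and $j \geq 1$. This proves (i).

For (ii), fix $k$ and $\lambda>1$. Since $q_j \to 2$, every ultraproduct of a subsequence of $(X_{>j})$ satisfies the parallelogram law, and so it is a Hilbert space. By Lemma~\ref{lem-ultra} there are $j$ and $l$ such that every subspace of $X_{>j}$ of dimension at most $k$ is fixed pointwise by an operator of norm at most $\lambda$ and rank at most $l$. The ultrapowers of $X_{\leq j}$ are isomorphic to Hilbert spaces. Lemma~\ref{lem-ultra}, applied to a constant sequence, therefore gives the same conclusion for $X_{\leq j}$, with some bound $l'$ on the rank. Given a $k$-dimensional subspace of $X$, we apply these two statements to its projections on $X_{\leq j}$ and $X_{>j}$. The direct sum of the two operators fixes the subspace pointwise, and has norm at most $\lambda$ and rank at most $l+l'$.

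For (iii), let $Y$ be either $X$ or $X \oplus_2 \ell_2$. For each $j$ write $Y=H_j \oplus_2 F_j$, where $F_j$ is the sum of the other summands. Since $n_j<k_{j+1}$, inequality~\eqref{eq-sum} gives $d_{n_j}(F_j) \leq D_{j-1}=\sqrt{D_j}$. By Theorem~\ref{thm-block},
$$ \pi(Y) \gtrsim \bigl( D_j^{-1/10}+D_j^{-1/2} \bigr)^{-1/4} \gtrsim D_j^{1/40} $$
for every $j$, and so $\pi(Y)=\infty$. The last assertion of the theorem follows, since an FDD and the uniform projection property each imply the $\pi$-property.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor-hereditary}}]
Let $X$ be the space given by Theorem~\ref{thm-main} for the sequence $(\delta_k^0)$ of Theorem~\ref{thm-JS}, and let $Y$ be a closed subspace of $X$. Every ultrapower of $Y$ is uniformly convex, hence reflexive. It also satisfies $d_k \leq \delta_k^0$ for all $k$, hence has the approximation property. The corollary follows from Lemma~\ref{lem-ultra}, applied to the constant sequence $Y_m=Y$.
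\end{proof}

\end{document}
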